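\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{parag}[theorem]{}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Gal}{\operatorname{Gal}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\emptyset}{\varnothing}

\begin{document}

\title[Rational chain connectedness in positive characteristic]{Smooth rationally chain connected varieties need not be rationally connected}
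\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 14M22. Secondary: 14G17, 14M20, 14G12.}
\keywords{Rationally connected variety, rationally chain connected variety, unirational surface, positive characteristic, Brauer--Manin obstruction.}

\begin{abstract}
In characteristic zero, a smooth projective variety is rationally connected as soon as it is rationally chain connected. We show that this fails in every positive characteristic and in every dimension $n\ge3$. The construction also gives simply connected unirational surfaces without a pencil of rational curves, and simply connected surfaces over global function fields whose lack of rational points is not explained by the Brauer--Manin obstruction.
\end{abstract}

\maketitle

\section{Definitions and statements of results}

Throughout, $p$ is a prime number. Varieties are geometrically integral. A variety is called \emph{simply connected} if it has no nontrivial connected finite \'etale cover over an algebraic closure of the base field. A \emph{rational curve} is an integral proper curve, possibly singular, whose normalization is $\proj^1$.

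\begin{definition}
Let $V$ be a proper variety over a field $\bk$, and let $\Omega\supseteq\bk$ be an uncountable algebraically closed field.
\begin{enumerate}
\item $V$ is \emph{rationally connected} if two general points of $V_\Omega$ lie on a rational curve.
\item $V$ is \emph{rationally chain connected} if two general points of $V_\Omega$ lie on a connected curve all of whose components are rational.
\end{enumerate}
These properties do not depend on $\Omega$, and they agree with the ones defined by means of families of curves \cite[IV.3.2, IV.3.6]{Kol}.
\end{definition}

The cone over an elliptic curve satisfies (2) and not (1). For \emph{smooth} projective varieties in characteristic zero, Koll\'ar, Miyaoka and Mori proved that the two conditions are equivalent (\cite{KMM}, \cite[IV.3.10]{Kol}). Their proof deforms a chain to an irreducible curve, and it needs free rational curves, which may not exist in characteristic $p$. As far as we know, it has remained open whether the equivalence itself survives. The question matters because bend-and-break produces only chains: smooth Fano varieties and projective globally $F$-regular varieties are known in this way to be rationally chain connected (see \cite{JLR} and its introduction).

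Our main result answers the question in the negative. All proofs are given in Section~\ref{Sec:Proofs}.

\begin{theorem}\label{thmA}
For every $p$ there exist a simply connected smooth projective threefold $Z$ over $\FF_p$, a morphism $f:Z\to\proj^1$ with a section, and a dense open subset $Z^\circ\subset Z$, such that the following hold over every algebraically closed field $\Omega$ of characteristic $p$:
\begin{enumerate}
\item[(a)] all but finitely many closed fibers of $f$ are smooth unirational surfaces;
\item[(b)] every rational curve in $Z_\Omega$ which meets $Z^\circ_\Omega$ is contained in a fiber of $f$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corA}
Let $\bk$ be a field of positive characteristic and let $n\ge3$. There exists a simply connected smooth projective variety of dimension $n$ over $\bk$ which is rationally chain connected and is not rationally connected.
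\end{corollary}

The fibers in \ref{thmA} are copies of one surface $Y$, which carries an involution. The quotient of $Y$ by this involution answers a question of L\"uroth type.

\begin{definition}
Let $X$ be a smooth projective surface over an algebraically closed field.
\begin{enumerate}
\item $X$ is \emph{purely inseparably unirational} if there is a purely inseparable dominant rational map $\proj^2\dashrightarrow X$.
\item A \emph{pencil of rational curves} on $X$ is a surjective morphism from a blowing-up of $X$ to a curve, such that all but finitely many closed fibers have only rational components.
\end{enumerate}
\end{definition}

Zariski's non-rational unirational surfaces \cite{Zar} are purely inseparably unirational, and so are many supersingular K3 surfaces \cite{KSc}. A purely inseparably unirational surface is simply connected, whereas Shioda \cite{Shi} found unirational surfaces with fundamental group of order $5$. The next result shows that the fundamental group is not the only obstruction.

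\begin{theorem}\label{thmB}
Let $\bk$ be an algebraically closed field of characteristic $p$. There exists a simply connected unirational smooth projective surface $X$ over $\bk$ such that, for every curve $T$, every dominant rational map $T\times\proj^1\dashrightarrow X$ has even separable degree. In particular, $X$ is not purely inseparably unirational and has no pencil of rational curves.
\end{theorem}

\begin{definition}
Let $S$ be a smooth projective variety over a global field $K$. The \emph{Brauer--Manin set} $S(\mathbf{A}_K)^{\Br}$ consists of the families $(s_v)\in\prod_v S(K_v)$, where $v$ runs over the places of $K$, which satisfy $\sum_v\inv_v\alpha(s_v)=0$ for all $\alpha\in\Br S$. It contains $S(K)$.
\end{definition}

Kebekus, Pereira and Smeets \cite[Thm.~1.1]{KPS} gave the first unconditional examples of simply connected varieties with $S(\mathbf{A}_K)^{\Br}\neq\emptyset$ and $S(K)=\emptyset$. These are fourfolds over global function fields of sufficiently large characteristic. We obtain surfaces, in every positive characteristic.

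\begin{theorem}\label{thmC}
For every $p$ there exist a finite field $\FF$ of characteristic $p$ and a smooth projective surface $S$ over $K=\FF(t)$, simply connected and geometrically unirational, such that
$$
S(\mathbf{A}_K)^{\Br}\neq\emptyset\qquad\text{and}\qquad S(K)=\emptyset .
$$
\end{theorem}

\section*{Remarks and examples}

\noindent{\bf The surface.}
Let $q\ge5$ be a power of $p$. All three theorems come from the equation
\begin{equation}\label{eq}
z^{q+1}=(1-xy^q)(1-x^qy)
\end{equation}
and the involution $\sigma$ which exchanges $x$ and $y$. The quotient by $\sigma$ is a cyclic cover of the plane branched along the Ballico--Hefez curve. That cover was studied by Hoang and Shimada \cite{HS}, and its unirationality is their result.

What we prove is that a rational curve on the quotient never has an irreducible preimage of degree two, unless that preimage has constant $x$ and $y$. The tool is the quadratic differential $dx\,dy/z^{q-1}$. The use of symmetric differentials to control rational curves goes back to Bogomolov \cite{Bog}. In characteristic $p$, Church \cite{Chu} combined differentials of this diagonal shape with descent along Frobenius to show that certain product-quotient surfaces are not unirational. Here the surface \emph{is} unirational. The differential forces each rational curve to be tangent to one of two foliations, and $\sigma$ exchanges them.

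\medskip
\noindent{\bf Fibrations.}
The closest precedent of \ref{thmA} known to us is an example of Gounelas \cite[\S8]{Gou}: a smooth projective variety whose tower of maximal rationally connected quotients ends with a point, but whose fundamental group is infinite. Such a variety is not rationally chain connected. In \ref{thmA} the section supplies the missing chains.

\begin{example}
Let $p=5$ and $g=t^3-t$. The threefold $Z$ of \ref{thmA} can be chosen birational to the hypersurface
$$
z^6=(1-a^6+g^3b^6)^2-g\,(a^5b-g^2ab^5)^2
$$
of $\aff^4$, the morphism $f$ being given by $t$. This is \eqref{eq} for $q=5$, $x=a+b\sqrt g$ and $y=a-b\sqrt g$. A section is $a=b=0$, $z=1$.
\end{example}

\begin{remarks}
\begin{enumerate}
\item We do not know whether \ref{corA} holds for $n=2$, and our examples do not decide whether smooth Fano varieties are rationally connected.
\item The dimension in \ref{thmC} is the smallest possible, since a simply connected smooth projective curve is a conic and satisfies the Hasse principle.
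\item Over number fields, Colliot-Th\'el\`ene conjectures that the Brauer--Manin obstruction is the only one for rationally connected varieties. By \ref{thmC}, a function field version needs a separability hypothesis. For weak approximation, a related failure was found by Valloni \cite{Val} on a supersingular K3 surface in characteristic $2$.
\end{enumerate}
\end{remarks}

\section{Preliminaries to the proofs}

From now on, $q$ is a power of $p$ with $q\ge5$. In \ref{genus}--\ref{key}, $\Omega$ is an algebraically closed field of characteristic $p$ and $E/\Omega$ is a function field in one variable, of genus $g$. For $x\in E\setminus\Omega$ we put $\deg x=[E:\Omega(x)]$. Recall that $dx=0$ if and only if $x\in E^p$.

\begin{lemma}\label{genus}
Let $x,y,z\in E$ satisfy \eqref{eq}, with $dx\neq0$, $dy\neq0$ and $z\neq0$. Then
$$
(q-3)(\deg x+\deg y)\le 4g-4 .
$$
\end{lemma}

\begin{proof}
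Let $v$ be the normalized valuation of a place of $E/\Omega$. Write $x=x_1/x_0$ and $y=y_1/y_0$, where
$$
\min(v(x_0),v(x_1))=0=\min(v(y_0),v(y_1)).
$$
Thus $v(x_0)$ and $v(y_0)$ are the orders of the poles of $x$ and $y$ at $v$. Put
\begin{gather*}
A=x_0y_0^q-x_1y_1^q,\qquad B=x_0^qy_0-x_1^qy_1,\qquad z_1=x_0y_0z,\\
\alpha=x_0\,dx_1-x_1\,dx_0=x_0^2\,dx,\qquad \beta=y_0\,dy_1-y_1\,dy_0=y_0^2\,dy .
\end{gather*}
Equation \eqref{eq} becomes $z_1^{q+1}=AB$, so $A,B,z_1,\alpha,\beta$ are nonzero and regular at $v$. Since $dA=y_0^q\,dx_0-y_1^q\,dx_1$, we have
$$
A\,dx_0-x_0\,dA=y_1^q\,\alpha,\qquad A\,dx_1-x_1\,dA=y_0^q\,\alpha .
$$
Both left hand sides have valuation at least $v(A)-1$, and one of $y_0,y_1$ is a unit. So $v(\alpha)\ge v(A)-1$, and by symmetry $v(\beta)\ge v(B)-1$. We deduce that
$$
v(\alpha)+v(\beta)\ge(q-1)\,v(z_1).
$$
Indeed, this is clear if $v(z_1)=0$. If $v(z_1)\ge1$, the left hand side is at least $(q+1)v(z_1)-2\ge(q-1)v(z_1)$. In terms of $x,y,z$, the inequality reads
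$$
v(dx)+v(dy)-(q-1)\,v(z)\ge(q-3)\big(v(x_0)+v(y_0)\big).
$$
Summing over all places gives the result.
\end{proof}

\begin{parag}\label{nonzero}
\emph{Let $x,y\in E\setminus\Omega$ be exchanged by a field automorphism $\phi$ of $E$. Then $(1-xy^q)(1-x^qy)\neq0$.}

Indeed, $\phi$ exchanges the two factors. If one of them is zero then both are, so $x=y^{-q}=x^{q^2}$ and $x\in\Omega$.
\end{parag}

\begin{proposition}\label{key}
Let $x,y,z\in E$ satisfy \eqref{eq}. Let $\phi$ be a field automorphism of $E$ with $\phi(\Omega)=\Omega$, $\phi(x)=y$ and $\phi(y)=x$. Assume one of the following:
\begin{enumerate}
\item[(a)] $E$ is a rational function field $\Omega(t)$;
\item[(b)] $\phi$ has order $2$, its fixed field is a rational function field $\Omega(t)$, and $\phi(z)=z$.
\end{enumerate}
Then $x,y\in\Omega$.
\end{proposition}

\begin{proof}
Suppose not. Then neither $x$ nor $y$ belongs to $\Omega$, and $z\ne0$ by \ref{nonzero}. Let $r$ be the largest integer such that $x\in E^{p^r}$. Applying $\phi$ shows that $r$ is also the largest integer such that $y\in E^{p^r}$. Then $z^{q+1}\in E^{p^r}$, hence $z\in E^{p^r}$ because $q+1$ is prime to $p$. Equation \eqref{eq} has coefficients in $\FF_p$, and $\phi$ commutes with the extraction of $p^r$-th roots. So we may replace $x,y,z$ by their $p^r$-th roots and assume that $dx\neq0$ and $dy\neq0$.

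In case (a) we have $g=0$, which contradicts \ref{genus}.

Consider case (b). If $x\in\Omega(t)$ then $y=x$ and $z\in\Omega(t)$, and we contradict (a), applied to the identity automorphism of $\Omega(t)$. So $E=\Omega(t,x)$. Riemann's inequality \cite[Cor.~3.11.4]{Sti} gives
$$
g\le(\deg t-1)(\deg x-1)=\deg x-1 .
$$
As $\phi$ is an $\Omega$-automorphism, $\deg y=\deg x\ge g+1$. By \ref{genus},
$$
4g-4\ge 2(q-3)(g+1)\ge 4g+4,
$$
which is absurd.
\end{proof}

\begin{parag}\label{Yc}
Let $\bk$ be a perfect field of characteristic $p$ and let $c\in\bk^*$. The surface
\begin{equation}\label{eqc}
c\,z^{q+1}=(1-xy^q)(1-x^qy)
\end{equation}
in $\aff^3$ is geometrically integral, by Eisenstein's criterion at $1-xy^q$. Let $L_c$ be its function field. Let $Y_c$ be the minimal resolution of the normalization of $\proj^1\times\proj^1$ in $L_c$, and let
$$
\rho=(x,y):Y_c\to\proj^1\times\proj^1
$$
be the natural morphism. Then $Y_c$ is a smooth projective surface which contains the smooth locus of \eqref{eqc} as an open subset. Over the open subset of $\aff^2$ where the right hand side of \eqref{eqc} is nonzero, $Y_c$ coincides with the surface \eqref{eqc}.

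A $\bk$-automorphism of $L_c$ which induces an automorphism of $\proj^1\times\proj^1$ acts on the normalization, hence on $Y_c$. This applies to
$$
\sigma(x,y,z)=(y,x,z).
$$
Over an algebraically closed field, rescaling $z$ identifies $Y_c$ with $Y_1$, compatibly with $\rho$ and $\sigma$.
\end{parag}

\begin{lemma}\label{Yprop}
With notation as in \ref{Yc}:
\begin{enumerate}
\item[(a)] $Y_c$ is unirational and simply connected;
\item[(b)] if $c$ is a square in $\bk$, then $\sigma$ fixes pointwise a curve in $Y_c$, and it fixes a point $P\in Y_c(\bk)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) (Compare \cite{HS}.) Let $\xi=x^{1/q}$ and $\eta=z/(1-\xi y)$. Since $1-xy^q=(1-\xi y)^q$, equation \eqref{eqc} gives $c\,\eta^{q+1}(1-\xi y)=1-\xi^{q^2}y$, that is,
$$
y\,(c\,\xi\eta^{q+1}-\xi^{q^2})=c\,\eta^{q+1}-1 .
$$
The coefficient of $y$ is nonzero, for otherwise $\xi^{q^2-1}=c\,\eta^{q+1}=1$. So $y$ and $z=\eta(1-\xi y)$ belong to $\bk(\xi,\eta)$. Hence $L_c(\xi)=\bk(\xi,\eta)$ is a rational field, purely inseparable over $L_c$.

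Now assume that $\bk$ is algebraically closed. We obtain a surjective morphism $R\to Y_c$, where $R$ is a smooth projective rational surface and $\bk(R)/L_c$ is purely inseparable. Separable and purely inseparable extensions are linearly disjoint, so a connected \'etale cover of $Y_c$ pulls back to a connected \'etale cover of $R$. Its degree is therefore $1$.

(b) Write $c=u^2$, and let $\Gamma$ be the smooth projective plane curve with affine equation $u\,b^{q+1}=1-a^{q+1}$. The rational map $(a,b)\mapsto(a,a,b^2)$ extends to a nonconstant morphism $\Gamma\to Y_c$, whose image is fixed pointwise by $\sigma$. Let $P$ be the image of $(1,0)\in\Gamma(\bk)$.
\end{proof}

\begin{lemma}\label{equiv}
Let $\Omega\supseteq\bk$ be an algebraically closed field. Let $D$ be a smooth projective curve over $\Omega$ and $\iota$ an automorphism of $D$ of order $2$ with $D/\iota\cong\proj^1$. If a morphism $h:D\to(Y_c)_\Omega$ satisfies $h\circ\iota=\sigma\circ h$, then $\rho\circ h$ is constant, and its value lies on the diagonal $\Delta$ of $\proj^1\times\proj^1$.
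\end{lemma}

\begin{proof}
We may assume that $c=1$. The two components of $\rho\circ h$ are exchanged by $\iota$, so it is enough to prove that $\rho\circ h$ is constant. If it is not, these components are nonconstant elements $x,y$ of $E=\Omega(D)$. By \ref{nonzero}, $h$ maps a dense open subset of $D$ into the surface \eqref{eq}. Its third coordinate $z\in E$ is fixed by $\iota$, and this contradicts \ref{key}(b).
\end{proof}

\begin{parag}\label{twist}
Let a finite group $G$ act on a smooth projective variety $Y$ over $\bk$. Let $K'/K$ be a Galois extension with group $G$, where $\bk\subseteq K$. The \emph{twist} of $Y$ by $K'/K$ is the quotient $S$ of $Y\times_\bk\Spec K'$ by the diagonal action of $G$. By Galois descent:
\begin{itemize}
\item $S$ is a smooth projective variety over $K$, and $S_{K'}\cong Y_{K'}$;
\item $S(K)$ is the set of $G$-equivariant $\bk$-morphisms $\Spec K'\to Y$;
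\item if $\gamma$ is a $G$-invariant zero-cycle supported on $Y(\bk)$, there is a unique zero-cycle $\gamma_S$ on $S$ whose pullback to $Y_{K'}$ is $\gamma_{K'}$, and it has the same degree as $\gamma$.
\end{itemize}
\end{parag}

We also need three published results.

\begin{parag}\label{CP}
(Cossart and Piltant \cite{CP}.) \emph{If $Z_0$ is a projective threefold over a perfect field of characteristic $p$, there is a projective birational morphism $Z\to Z_0$, with $Z$ smooth, which is an isomorphism over the smooth locus of $Z_0$.}
\end{parag}

\begin{parag}\label{KS}
(Kato and Saito \cite{KSa}.) \emph{On a simply connected smooth projective surface $V$ over a finite field $\FF$, every zero-cycle of degree $0$ is rationally equivalent to $0$.}

Indeed, their theorem identifies the group of classes of such cycles with the kernel of $\pi_1^{\rm ab}(V)\to\Gal(\overline\FF/\FF)$, and this kernel is a quotient of $\pi_1(V_{\overline\FF})$.
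\end{parag}

\begin{parag}\label{pairing}
(See \cite[\S6.4]{CTS}.) \emph{Let $S$ be a proper variety over a field $K$ and let $\alpha\in\Br S$. Evaluation at closed points, followed by corestriction, defines a homomorphism $\gamma\mapsto\alpha(\gamma)\in\Br K$ on zero-cycles. It depends only on the rational equivalence class of $\gamma$, and it commutes with extension of $K$.}
\end{parag}

\section{Proofs}\label{Sec:Proofs}

In this section, $C$ is an elliptic curve over $\FF_p$, $\iota$ is the automorphism $-1$ of $C$, and $\pi:C\to C/\iota=\proj^1$ is the quotient map.

\begin{proof}[Proof of \ref{thmA}]
Let $Y$ be the surface $Y_1$ over $\FF_p$. Let $Z_0$ be the quotient of $Y\times C$ by the involution $(\sigma,\iota)$, and let $f_0:Z_0\to\proj^1$ be the morphism induced by $\pi$. Let $U\subset\proj^1$ be the complement of the branch locus of $\pi$, and put $C_U=\pi^{-1}(U)$. Since $C_U\to U$ is an \'etale double cover, we have
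\begin{equation}\label{cart}
f_0^{-1}(U)\times_U C_U\cong Y\times C_U ,
\end{equation}
and the covering involution of the left hand side corresponds to $(\sigma,\iota)$. So $f_0$ is smooth over $U$, with geometric fibers isomorphic to $Y$.

Choose $Z\to Z_0$ as in \ref{CP} and let $f:Z\to\proj^1$ be the composite. Then $f^{-1}(U)=f_0^{-1}(U)$, so (a) follows from \ref{Yprop}(a). Let $P\in Y(\FF_p)$ be fixed by $\sigma$, as in \ref{Yprop}(b). The inclusion $\{P\}\times C_U\subset Y\times C_U$ descends to a section of $f$ over $U$. As $Z$ is proper, this extends to a section $s:\proj^1\to Z$.

Let $W\subset f^{-1}(U)$ be the image of $\rho^{-1}(\Delta)\times C_U$. It is closed in $f^{-1}(U)$ and has dimension $2$. Put $Z^\circ=f^{-1}(U)\setminus W$. For the rest of the proof we work over $\Omega$.

We prove (b). Let $\nu:\proj^1\to Z$ be a morphism such that $f\circ\nu$ is not constant. Put $U'=(f\circ\nu)^{-1}(U)$ and consider the \'etale double cover
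$$
D^\circ=U'\times_U C_U\longrightarrow U' .
$$
It is connected, because a section would give a nonconstant rational map from $\proj^1$ to $C$. Let $D$ be the smooth completion of $D^\circ$ and $\iota'$ its covering involution, so that $D/\iota'\cong\proj^1$. By \eqref{cart}, the base change of $\nu|_{U'}$ is a morphism $D^\circ\to Y\times C_U$ which intertwines $\iota'$ and $(\sigma,\iota)$. Its first component extends to $h:D\to Y$, and $h\circ\iota'=\sigma\circ h$. By \ref{equiv}, $h(D)\subseteq\rho^{-1}(\Delta)$, so $\nu(U')\subseteq W$. The points of $\proj^1\setminus U'$ are mapped outside $f^{-1}(U)$. Hence $\nu(\proj^1)$ does not meet $Z^\circ$, which proves (b).

It remains to show that $Z$ is simply connected. The morphism $f^{-1}(U)\to U$ is smooth and proper, and its geometric fibers are simply connected by \ref{Yprop}(a). By the homotopy exact sequence \cite[X.1.4]{SGA1}, it induces an isomorphism of fundamental groups, whose inverse is induced by $s$. As $Z$ is normal, $\pi_1(f^{-1}(U))\to\pi_1(Z)$ is surjective. So $s$ induces a surjection $\pi_1(U)\to\pi_1(Z)$. This surjection factors through $\pi_1(\proj^1)=1$.
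\end{proof}

\begin{proof}[Proof of \ref{corA}]
Keep the above notation, and take $\Omega\supseteq\bk$ uncountable. Each closed fiber of $f$ over $U$ is the image of a smooth projective rational surface, so any two of its points are joined by a chain of rational curves. Each such fiber meets the rational curve $s(\proj^1)$. Hence any two points of $f^{-1}(U)$ are joined by a chain of rational curves, and $Z$ is rationally chain connected.

Two general points of $Z_\Omega$ belong to $Z^\circ_\Omega$ and to different fibers of $f$. By \ref{thmA}(b), no rational curve contains both. So $Z$ is not rationally connected.

Finally, $Z_\bk\times\proj^{n-3}$ is simply connected and rationally chain connected. It is not rationally connected, since a rational curve through two general points would project to a rational curve through two general points of $Z_\Omega$.
\end{proof}

\begin{proof}[Proof of \ref{thmB}]
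Let $Y=Y_1$ and $L=L_1$, over $\bk$. The fixed field of $\sigma$ in $L$ is
$$
M=\bk(x+y,\,xy,\,z).
$$
Let $X$ be a smooth projective surface with function field $M$. It is unirational by \ref{Yprop}(a).

Let $X'\to X$ be a connected \'etale cover. Some blowing-up of $Y$ maps onto $X$, and it is simply connected. So this map lifts to $X'$, and $M\subseteq\bk(X')\subseteq L$. Suppose that $\bk(X')=L$. Then $\sigma$ acts on $X'$ as a nontrivial covering transformation, hence without fixed points. But the birational map $Y\dashrightarrow X'$ commutes with $\sigma$ and is defined outside a finite set, while $\sigma$ fixes a curve of $Y$ pointwise by \ref{Yprop}(b). This contradiction shows that $X$ is simply connected.

A dominant rational map $T\times\proj^1\dashrightarrow X$ gives a finite extension $M\subseteq F(t)$, where $F=\bk(T)$. Embed $L$, over $M$, in an algebraic closure of $F(t)$, and let $\Omega$ be the algebraic closure of $F$ in that field. We claim that
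\begin{equation}\label{lift}
L\subseteq F(t).
\end{equation}
We have $z\in F(t)$, and $x,y$ are the two distinct roots of a quadratic polynomial over $F(t)$. They do not both belong to $\Omega$, since $\Omega$ has transcendence degree $1$ over $\bk$.

If $x\notin\Omega(t)$, then $\Omega(t,x)/\Omega(t)$ is Galois of degree $2$. Its nontrivial automorphism exchanges $x,y$ and fixes $z$, contradicting \ref{key}(b). So $x,y\in\Omega(t)$. If $x\notin F(t)$, then $x$ and $y$ are conjugate over $F(t)$. As $\Omega(t)/F(t)$ is normal, they are exchanged by an $F(t)$-automorphism of $\Omega(t)$. This automorphism preserves $\Omega$, contradicting \ref{key}(a). So \eqref{lift} holds.

Since $L/M$ is separable of degree $2$, the separable degree of $F(t)/M$ is even. Taking $T=\proj^1$ shows that $X$ is not purely inseparably unirational.

Suppose finally that $X$ has a pencil of rational curves. We pass to the perfect closure and apply Tsen's theorem, as Daigle does for pencils in the affine plane \cite[proof of Thm.~1.5]{Dai}. By Stein factorization, we may assume that the function field $F_0$ of the base is algebraically closed in $M$. The generic fiber is then geometrically integral \cite[Ch.~7]{Bad}. Its normalization over the perfect closure of $F_0$ is smooth. So there is a finite purely inseparable extension $F/F_0$ such that $MF$ is the function field of a smooth projective curve $N$ over $F$.

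Spread $N$ out to a smooth family over a curve with function field $F$. All but finitely many closed fibers of this family are birational to fibers of the pencil, so $N$ has genus $0$. By Tsen's theorem, $N$ has an $F$-point, and $MF=F(t)$. This extension of $M$ is purely inseparable, which contradicts \eqref{lift}.
\end{proof}

\begin{proof}[Proof of \ref{thmC}]
Choose an odd prime $m\neq p$, and choose $q\ge 5$ with $q\equiv1\pmod m$. Let $\FF$ be a finite field containing $\FF_{q^2}$ over which all geometric points of $C$ killed by $2m$ are rational. We now regard $C$ as a curve over $\FF$. Choose $\epsilon\in C(\FF)$ and $\zeta\in\FF_q^*$ of order $m$. Let $c$ be the square of a generator of $\FF^*$. As $q+1$ divides $|\FF^*|$ and $q+1>2$,
\begin{equation}\label{notpower}
\text{$c$ is not a $(q+1)$-th power in $\FF$.}
\end{equation}

Let $Y=Y_c$, over $\FF$. The dihedral group
$$
G=\langle\sigma,\tau\mid\sigma^2=\tau^m=(\sigma\tau)^2=1\rangle
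$$
acts on $Y$, with $\sigma$ as in \ref{Yc} and
$$
\tau(x,y,z)=(\zeta x,\zeta^{-1}y,z).
$$
It also acts faithfully on $C$, by $\sigma(a)=-a$ and $\tau(a)=a+\epsilon$. The curve $C/G$ is the quotient of the elliptic curve $C/\langle\epsilon\rangle$ by $-1$. So $K'=\FF(C)$ is a Galois extension of $K=\FF(C/G)=\FF(t)$, with group $G$. Let $S$ be the twist of $Y$ by $K'/K$. By \ref{Yprop}(a), $S$ is simply connected and geometrically unirational.

\smallskip
We first show that $S(K)=\emptyset$. A point of $S(K)$ gives a $G$-equivariant $\FF$-morphism $h:C\to Y$. By \ref{equiv}, $\rho\circ h$ is constant, with value on $\Delta$. This value is fixed by $\tau$, so it is $(0,0)$ or $(\infty,\infty)$. Thus the image under $h$ of the origin of $C$ is an $\FF$-point of $\rho^{-1}(0,0)$ or of $\rho^{-1}(\infty,\infty)$. These two fibers are exchanged by the automorphism
$$
(x,y,z)\mapsto\big(1/x,\ 1/y,\ z/(xy)\big)
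$$
of $Y$. The first of them is given by $c\,z^{q+1}=1$, which has no solution in $\FF$ by \eqref{notpower}. Hence $S(K)=\emptyset$.

\smallskip
Next we construct a zero-cycle of degree $1$ on $S$. By \ref{Yprop}(b), some $P\in Y(\FF)$ is fixed by $\sigma$. The surface \eqref{eqc} is smooth at the general point of the curve $b\mapsto(b^{-q},b,0)$, so this parametrization extends to a morphism $j:\proj^1\to Y$. We have $\tau(j(b))=j(\zeta^{-1}b)$, so $Q=j(0)\in Y(\FF)$ is fixed by $\tau$. The zero-cycle
$$
\gamma=\sum_{i=0}^{m-1}[\tau^iP]-\frac{m-1}{2}\big([Q]+[\sigma Q]\big)
$$
is $G$-invariant and has degree $1$. Let $\gamma_S$ be the corresponding cycle on $S$ (see \ref{twist}). We claim that, for every place $v$ of $K$,
\begin{equation}\label{local}
\text{$\gamma_S$ is rationally equivalent on $S_{K_v}$ to a point $s_v\in S(K_v)$.}
\end{equation}

Let $w$ be a place of $K'$ above $v$ and let $H\subseteq G$ be its decomposition group. Then $S_{K_v}$ is the twist of $Y$ by $K'_w/K_v$. If $w$ is unramified then $H$ is cyclic. If $w$ is ramified, it corresponds to a fixed point of some reflection $a\mapsto i\epsilon-a$. Such a point is killed by $2m$, so it is $\FF$-rational and $H$ is its stabilizer. This stabilizer contains no nontrivial translation, so it has order $2$. All elements of order $2$ of $G$ are conjugate. After changing $w$, we are therefore in one of two cases.

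\smallskip
\emph{Case 1: $H=\langle\sigma\rangle$.} The point $P$ defines a point $s_v\in S(K_v)$. Put
$$
\delta=\sum_{i=1}^{(m-1)/2}\big([\tau^iP]-[Q]\big).
$$
Since $\sigma\tau^iP=\tau^{-i}P$, we have $\gamma-[P]=\delta+\sigma\delta$. So the cycle $\gamma_S-[s_v]$ on $S_{K_v}$ is the direct image of $\delta_{K'_w}$ under the double cover $Y_{K'_w}\to S_{K_v}$. By \ref{KS}, $\delta$ is rationally equivalent to $0$ on $Y$. Base change and finite direct image preserve rational equivalence, so \eqref{local} holds.

\smallskip
\emph{Case 2: $H\subseteq\langle\tau\rangle$ and $w$ is unramified.} Let $\FF_v\subset K_v$ and $\FF_w\subset K'_w$ be the fields of constants. Then $K'_w=K_v\otimes_{\FF_v}\FF_w$ and $H=\Gal(\FF_w/\FF_v)$. So $S_{K_v}=V\times_{\FF_v}K_v$, where $V$ is the twist of $Y$ by $\FF_w/\FF_v$. The point $Q$ is fixed by $H$, so it defines $Q_V\in V(\FF_v)$. By \ref{KS}, the cycle $\gamma_V-[Q_V]$ is rationally equivalent to $0$ on $V$. Extending scalars to $K_v$ gives \eqref{local}, with $s_v=Q_V$.

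\smallskip
Now let $\alpha\in\Br S$. By \eqref{local} and \ref{pairing}, $\alpha(s_v)$ is the image in $\Br K_v$ of the global class $\alpha(\gamma_S)\in\Br K$. The reciprocity law gives
$$
\sum_v\inv_v\alpha(s_v)=\sum_v\inv_v\alpha(\gamma_S)=0 .
$$
So $(s_v)\in S(\mathbf{A}_K)^{\Br}$, and the proof is complete.
\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[B\u{a}d01]{Bad}
L.~B\u{a}descu, \emph{Algebraic surfaces}, Universitext, Springer, 2001.

\bibitem[Bog77]{Bog}
F.~A. Bogomolov, \emph{Families of curves on a surface of general type}, Dokl. Akad. Nauk SSSR \textbf{236} (1977), 1041--1044.

\bibitem[Chu25]{Chu}
B.~Church, \emph{Obstructions to unirationality for product-quotient surfaces over $\overline{\FF}_p$}, arXiv:2508.14876.

\bibitem[CP09]{CP}
V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic II}, J. Algebra \textbf{321} (2009), 1836--1976.

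\bibitem[CTS21]{CTS}
J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Ergeb. Math. Grenzgeb. (3), vol.~71, Springer, 2021.

\bibitem[Dai13]{Dai}
D.~Daigle, \emph{Generally rational polynomials in two variables}, arXiv preprint, July 2013.

\bibitem[Gou16]{Gou}
F.~Gounelas, \emph{Free curves on varieties}, Doc. Math. \textbf{21} (2016), 287--308; arXiv:1208.4055.

\bibitem[HS14]{HS}
Hoang Thanh Hoai and I.~Shimada, \emph{On Ballico--Hefez curves and associated supersingular surfaces}, arXiv:1402.3372.

\bibitem[JLR26]{JLR}
E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

\bibitem[KMM92]{KMM}
J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. \textbf{1} (1992), 429--448.

\bibitem[Kol96]{Kol}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3), vol.~32, Springer, 1996.

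\bibitem[KPS22]{KPS}
S.~Kebekus, J.~V. Pereira and A.~Smeets, \emph{Failure of the Brauer--Manin principle for a simply connected fourfold over a global function field, via orbifold Mordell}, Duke Math. J. \textbf{171} (2022); arXiv:1905.02795.

\bibitem[KS83]{KSa}
K.~Kato and S.~Saito, \emph{Unramified class field theory of arithmetical surfaces}, Ann. of Math. (2) \textbf{118} (1983), 241--275.

\bibitem[KS17]{KSc}
T.~Katsura and M.~Sch\"utt, \emph{Zariski K3 surfaces}, arXiv:1710.08661.

\bibitem[SGA1]{SGA1}
A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math., vol.~224, Springer, 1971.

\bibitem[Shi77]{Shi}
T.~Shioda, \emph{On unirationality of supersingular surfaces}, Math. Ann. \textbf{225} (1977), 155--159.

\bibitem[Sti09]{Sti}
H.~Stichtenoth, \emph{Algebraic function fields and codes}, 2nd ed., Grad. Texts in Math., vol.~254, Springer, 2009.

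\bibitem[Val26]{Val}
D.~Valloni, \emph{The Brauer--Manin obstruction to weak approximation on a constant K3 surface}, arXiv:2611.33908.

\bibitem[Zar58]{Zar}
O.~Zariski, \emph{On Castelnuovo's criterion of rationality $p_a=P_2=0$ of an algebraic surface}, Illinois J. Math. \textbf{2} (1958), 303--315.

\end{thebibliography}

\end{document}
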